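\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\def\M{{\mathcal{M}}}
\def\B{{\mathcal{B}}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\Op{{\rm Op}}
\def\pr{{\rm pr}}
\def\vol{{\rm vol}}
\def\dist{{\rm dist}}
\def\eps{\varepsilon}
\def\sa{\mathsf{a}}
\def\sfc{\mathsf{c}}
\def\sd{\mathsf{d}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{problem}[definition]{Problem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}

\title[Ergodicity of the isomonodromic foliation]{Ergodicity of the isomonodromic foliation on moduli spaces of flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

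\begin{abstract}
We study flat surfaces with a conical singularity whose angle is a multiple of $2\pi$. Such a singularity can be moved without changing the monodromy of the surface, and these moves define the isomonodromic foliation of the moduli space. We prove that this foliation is ergodic on every primitive component of a stratum of finite area $k$-differentials with $k\geq 3$, genus at least $3$, and an angle $4\pi$. Under a condition on the signature of the area form, the result also holds in lower genus, and for irrational angles in genus $0$. If there is only one integral singularity, then moving it along a straight line defines a weakly mixing flow.

These spaces carry no action of ${\rm SL}_2(\RR)$. Instead, we use the subharmonicity of the Hodge norm along the leaves to show that invariant functions are too regular to be discontinuous.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
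\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

Let $a=(a_1,\ldots,a_n)$ be positive real numbers with sum $2g-2+n$. A {\em flat surface of type $a$} is a closed oriented surface $C$ of genus $g$ with a Euclidean metric that has a cone of angle $2\pi a_i$ at a marked point $x_i$ for each $i$. We write $\M(a)$ for the space of these surfaces up to scaling; it is identified with $\M_{g,n}$~\cite{Tro}. If $ka$ is integral, then the surfaces whose holonomy consists of $k$-th roots of unity form a projectivized stratum of $k$-differentials $\M(a,k)\subset\M(a)$. These spaces carry the measures of Veech and of Masur--Veech, which are finite~\cite{Vee,Ngu,Sau}. Sauvaget computed their total masses when $a$ is rational and has no integral entry~\cite{Sau}.

\subsection{The isomonodromic foliation}

We say that $x_i$ is {\em integral} if $a_i$ is an integer. Such a point is a branch point of the developing map, and one can move its image while keeping the monodromy representation in the group of rigid motions fixed. These deformations are the leaves of the {\em isomonodromic foliation}. This foliation is the reason why the intersection numbers of~\cite{Sau} vanish at integral angles, and its transcendental nature is pointed out there.

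\begin{problem}\label{problem}
Is the isomonodromic foliation ergodic, i.e.\ is every measurable union of leaves of zero or full measure? Does it have a dense leaf?
\end{problem}

For $k=1$ this is the absolute period foliation, or Rel foliation. Its ergodicity was proved on principal strata by McMullen in genus $2$ and $3$~\cite{McM}, and by Calsamiglia--Deroin--Francaviglia and Hamenst\"adt in all genera~\cite{CDF,Ham}. Winsor treated most of the other strata~\cite{Win}. Chaika--Weiss proved that real Rel flows are mixing, assuming a measure classification of Brown--Eskin--Filip--Rodriguez Hertz, and gave a criterion for other orbit closures~\cite{CW}. These works use the action of ${\rm SL}_2(\RR)$ or the connectedness of the fibers of the period map. The action does not exist for $k\geq 3$, and we know of no earlier answer to Problem~\ref{problem} in this range.

Throughout the text, $\M$ is either a connected component of a stratum $\M(a,k)$, or the space $\M(a)$ for an arbitrary real vector $a$ in genus $0$. {\em We always assume that the holonomy is not contained in $\{\pm1\}$.} For instance, $\M$ may be any primitive component with $k\geq3$. The area is a hermitian form in the absolute periods, of signature
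$$
p=g-1+\sum_{i=1}^n(\lceil a_i\rceil-a_i),\qquad q=g-1+\sum_{i=1}^n(a_i-\lfloor a_i\rfloor).
$$

\begin{theorem}\label{th:main}
Assume that $p\geq 2$ and $q\geq 1$. If $a_1=2$, then the isomonodromic foliation of $\M$ is ergodic. The same holds if $a_1$ is an integer with $2\leq a_1\leq \min(p,q)-g+1$.
\end{theorem}

In particular, almost every leaf is dense and hence not algebraic. The condition on $(p,q)$ is automatic for $g\geq3$. It excludes exactly the cases where the transverse geometry is complex hyperbolic or elliptic, and it cannot be dropped. For $k=3$ and $a=(2,\frac13,\frac23)$, the monodromy is discrete in ${\rm PU}(1,1)$, so the periods define a non-constant first integral. Letting $k$ go to infinity, we obtain a statement about the whole moduli space of curves.

\begin{corollary}\label{cor:dense}
If $a$ is rational, $a_1=2$, $g\geq 2$ and $p\geq 2$, then the points of $\M(a)\simeq\M_{g,n}$ whose isomonodromic leaf is dense form a residual set.
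\end{corollary}

\subsection{A flow on strata of $k$-differentials}

Let $\Omega_1\to\M$ be the circle bundle of surfaces of area $1$ with a parallel unit vector field near $x_1$. It carries a natural finite measure. Moving $x_1$ at unit speed along the vector field defines a measure-preserving local flow on $\Omega_1$, the {\em Rel flow}.

\begin{theorem}\label{th:flow}
Under the hypotheses of Theorem~\ref{th:main}, the isomonodromic foliation of $\Omega_1$ is ergodic. If moreover $x_1$ is the only integral point, then the Rel flow is defined for all times almost everywhere, and it is weakly mixing.
\end{theorem}

\subsection{Hodge theory versus ${\rm SL}_2(\RR)$-dynamics}

A function that is constant along the leaves is locally a function of the absolute periods, and we study its Fourier transform. The proof has three steps.
\begin{enumerate}
\item A frequency is a cohomology class, and the logarithm of its Hodge norm is subharmonic along the leaves. Outside a proper analytic subset, it is harmonic only for multiples of the tautological class (Proposition~\ref{pr:fixed}).
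\item We integrate by parts along the leaves. This bounds the remaining $L^2$-mass at frequencies above $1/\eps$ by $O(\eps^{5/4})$ (Proposition~\ref{pr:reg}). The exponent comes from estimates along the boundary of the moduli space (Proposition~\ref{pr:growth}).
\item As $5/4>1$, this bound forces an indicator function to be constant. It also contradicts the uncertainty principle for functions that depend on the circle coordinate of $\Omega_1$.
\end{enumerate}

Several ingredients are borrowed. The subharmonicity is classical and is central in Forni's work~\cite{For}. DeWitt--Dolgopyat used pseudo-differential operators to turn the expansion of covectors into regularity for random diffeomorphisms of a closed manifold~\cite{DD}; see~\cite{DDZ} for ergodicity in that setting. Here the space is not compact and we have no uniform expansion. The passage from the foliation to the flow (Lemma~\ref{lem:flow}) uses the angular Fourier decomposition as in~\cite{PU,FM}. It is an analogue of the recent ergodicity theorem for irrational triangular billiards~\cite{OAI}, and we claim no originality for its principle.

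\subsubsection*{What is not proved} We do not settle Problem~\ref{problem} for all integral angles. The restriction on $a_1$ is used only in Proposition~\ref{pr:fixed}. For Veech's measure on $\M(a)$ in positive genus, we obtain Corollary~\ref{cor:dense} but not ergodicity.

\section{From Hodge theory to ergodicity}\label{sec:main}

In this section we describe the foliation in period coordinates and state two propositions, which are proved in the next sections. We deduce from them the ergodicity of the foliation.

\subsubsection*{Conventions} We assume the hypotheses of Theorem~\ref{th:main} and set $m=a_1$. We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ if also $B=O(A)$. All local statements are made in orbifold charts.

\subsection{Period coordinates}

Let $C^*$ be the complement of the non-integral points of a flat surface. Parallel vector fields form a unitary local system $L$ of rank one on $C^*$. The identity of the tangent bundle is a holomorphic $L$-valued $1$-form $\omega$. Let $\Omega$ be the space of surfaces of $\M$, of any area, with a unit vector $e\in L_{x_1}$. It is a $\CC^*$-bundle over $\M$, and $\Omega_1$ is the locus of area $1$. The vector $e$ identifies the local systems of nearby surfaces. Thus we have an exact sequence of flat bundles on $\Omega$
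$$
0\to K=\bigoplus_{x_i\text{ integral}}L_{x_i}\to V=H^1(C^*,\{\text{integral points}\};L)\overset{\pr}{\longrightarrow} H=H^1(C^*;L)\to 0.
$$
We use the following standard facts~\cite{Vee,DM,Thu,BCGGM}.
\begin{itemize}
\item The class of $\omega$ in $V$ is a holomorphic local coordinate on $\Omega$. Integration along a saddle connection is a linear form on $V$, defined up to a factor of modulus $1$.
\item We have $H=H^{1,0}\oplus H^{0,1}$, the summands being the spaces of square-integrable holomorphic and anti-holomorphic forms. They have dimensions $p$ and $q$, and $H^{1,0}$ varies holomorphically.
\item The area form $\langle\cdot,\cdot\rangle$ is a flat hermitian form on $H$. The two summands are orthogonal, the first is positive and the second is negative. Changing the sign on $H^{0,1}$ defines the {\em Hodge norm} $\|\cdot\|_X$ at $X\in\Omega$.
\end{itemize}
The volume forms of $K$ and $H$ are flat. Their product is the Masur--Veech measure $\nu$ on $\Omega$, up to a constant. We write $y\in H$ for the class of $\omega$, so that the area is $\langle y,y\rangle$. The isomonodromic leaves of $\Omega$ are the local fibers of $y$. A measurable function is {\em invariant} if it is locally a function of $y$.

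Let $\delta\in K$ be the class of $d(\chi e)$, where $\chi$ is a bump function equal to $1$ near $x_1$. Adding $s\delta$ to the period coordinates defines a local action $T_s$ of $\CC$ on $\Omega$. It preserves $\nu$ and $y$, and it is the Rel flow for real $s$. We denote by $\nabla$ the gradient in $s$, and we set $\Delta=\partial_s\partial_{\bar s}$.

\subsection{The Hodge norm along the leaves}

Near $X$, the space $H^{1,0}$ is the graph of a holomorphic map $A$ with values in the open unit ball of ${\rm Hom}(H^{1,0}_X,H^{0,1}_X)$. We set $B=\partial_sA$ at $X$. If $\xi=\xi'+\xi''$ is the Hodge decomposition of a class, then we set
$$
E_X(\xi)=\|B\xi'\|^2+\|B^*\xi''\|^2.
$$

\begin{lemma}\label{lem:hodge}
A non-zero flat section $\xi$ of $H$ satisfies $\Delta\log\|\xi\|^2\geq E(\xi)/\|\xi\|^2$. If $E(\xi)$ vanishes along a $T$-orbit, then $\xi'$ and $\xi''$ are flat along this orbit.
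\end{lemma}

\begin{proof}
The $(1,0)$-part of $\xi$ at $T_sX$ is $x+Ax$, where $(1-A^*A)x=\xi'-A^*\xi''$. Its differential at $s=0$ vanishes if $E_X(\xi)=0$, which gives the second statement. The same formula gives
$$
\|\xi\|^2_{T_sX}=\|\xi\|_X^2-4\,{\rm Re}\,(A(s)\xi',\xi'')+2|s|^2E_X(\xi)+O(|s|^3).
$$
Hence $\Delta\|\xi\|^2=2E(\xi)$, while $|\partial_s\|\xi\|^2|^2\leq 4\|B\xi'\|\|\xi''\|\|\xi'\|\|B^*\xi''\|\leq E(\xi)\|\xi\|^2$.
\end{proof}

\begin{definition}
A point $X\in\Omega$ is {\em non-degenerate} if $\bigcap_sH^{1,0}_{T_sX}=\CC y$ and $\bigcap_sH^{0,1}_{T_sX}=0$, where $s$ runs over a small disk.
\end{definition}

\begin{proposition}\label{pr:fixed}
The degenerate points form a proper closed analytic subset of $\Omega$.
\end{proposition}

\subsection{Regularity of invariant functions}\label{ssec:symbols}

A {\em symbol} is a real smooth function $\sfc(y,\eta)$ on $T^*\RR^d$ which is bounded together with all its derivatives. We denote by $\Op_\eps(\sfc)$ the Weyl quantization of $\sfc(y,\eps\eta)$ for $0<\eps\leq1$. These operators are self-adjoint and uniformly bounded on $L^2$, and we have~\cite[Chapter~4]{Zwo}
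\begin{equation}\label{eq:calculus}
\Op_\eps(\sfc)^2=\Op_\eps(\sfc^2)+O(\eps^2),\qquad [\Op_\eps(\sfc),\Op_\eps(\sd)]=-i\eps\,\Op_\eps(\{\sfc,\sd\})+O(\eps^2).
\end{equation}
The Fefferman--Phong inequality (\cite{FP}, \cite[Theorem~18.6.8]{Hor}) states that
\begin{equation}\label{eq:FP}
\sfc\geq 0\quad\Longrightarrow\quad \Op_\eps(\sfc)\geq -O(\eps^2).
\end{equation}
All the constants are controlled by finitely many derivatives of the symbols.

We apply this calculus on $H$. We identify a real covector $\eta$ with an element of $H$ by $\eta\cdot v={\rm Re}\langle v,\eta\rangle$. This identification is flat and preserves Hodge norms. Near a point with period $y_0$, we view an invariant function as a function on a fixed small ball around $y_0$, extended by $0$.

\begin{proposition}\label{pr:reg}
Let $X_0\in\Omega_1$ be a non-degenerate point with period $y_0$. There exists a symbol $\sa\geq0$ such that
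$$
\sa(y,\eta)\gtrsim\frac{\dist(\eta,\CC y)^2}{1+|\eta|^2}\ \text{ for $y$ near $y_0$},\qquad\text{and}\qquad(\Op_\eps(\sa)f,f)\lesssim\eps^{5/4},
$$
uniformly over all invariant functions $f\colon\Omega\to\CC$ with $|f|\leq1$.
\end{proposition}

\subsection{Ergodicity of the foliation}

Let $X_0$ be as in Proposition~\ref{pr:reg} and let $O$ be a small ball around $y_0$. Let $f$ be an invariant function with $|f|\leq 1$ and $f(\lambda X)=(\lambda/|\lambda|)^jf(X)$ for $\lambda\in\CC^*$. We assume that $j\eps\in\{0,1\}$. Let $\zeta$ be a cut-off function equal to $1$ on $O$, and set
$$
\sfc_1=\frac{\zeta\,\eta\cdot y}{\sqrt{1+|\eta|^2}},\qquad \sfc_2=\frac{\zeta\,(\eta\cdot iy-j\eps)}{\sqrt{1+|\eta|^2}},\qquad \eta_*(y)=j\eps\,\frac{iy}{\langle y,y\rangle}.
$$
The two numerators quantize to first order differential operators. By homogeneity, these send $f$ to functions of norm $O(\eps)$, so $\|\Op_\eps(\sfc_i)f\|=O(\eps)$. Over $O$ we have $\sa+\sfc_1^2+\sfc_2^2\gtrsim|\eta-\eta_*|^2/(1+|\eta|^2)$. Therefore Proposition~\ref{pr:reg}, \eqref{eq:calculus} and \eqref{eq:FP} imply, for every symbol $\sfc$ supported over $O$,
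\begin{equation}\label{eq:key}
\sfc^2\lesssim\frac{|\eta-\eta_*|^2}{1+|\eta|^2}\quad\Longrightarrow\quad\|\Op_\eps(\sfc)f\|^2\lesssim\eps^{5/4}.
\end{equation}
Below, $\zeta_0\geq0$ is a non-zero smooth function supported in $O$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $f$ be the pull-back to $\Omega$ of the indicator function of a measurable union of leaves. Then $j=0$ and $\eta_*=0$. We apply~\eqref{eq:key} to $\sfc=\zeta_0\sin(\eta\cdot v)$ for a fixed $v\in H$. As $f$ takes the values $0$ and $1$, we get
$$
\int\zeta_0^2\,|f(y+\eps v)-f(y-\eps v)|\,dy=\int\zeta_0^2\,|f(y+\eps v)-f(y-\eps v)|^2\,dy=o(\eps).
$$
Thus the distributional derivatives of $f$ vanish on $O$. Hence $f$ is locally constant almost everywhere on the non-degenerate locus. This locus is connected and of full measure by Proposition~\ref{pr:fixed}.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{th:flow}]
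We extend a bounded invariant function from $\Omega_1$ to $\Omega$ by scaling, and expand it in Fourier series along the circle. Each coefficient is invariant. By Theorem~\ref{th:main}, the zeroth coefficient is constant and the others have constant modulus. Suppose that one of the others is non-zero. Normalizing it and taking powers, we obtain functions $f$ as above with $|f|=1$ and $j$ arbitrarily large. We take $\eps=1/j$.

After shrinking $O$, we choose a vector field $V_1$ on $O$ with $\langle V_1,y\rangle=0$ and $\langle V_1,V_1\rangle\neq0$, and we set $V_2=iV_1$. The symbols $\sd_i=\zeta_0\,\eta\cdot V_i/\sqrt{1+|\eta|^2}$ satisfy the hypothesis of~\eqref{eq:key}. If $\sd=\{\sd_1,\sd_2\}$, then~\eqref{eq:calculus} gives
$$
\eps\,|(\Op_\eps(\sd)f,f)|\leq2\,\|\Op_\eps(\sd_1)f\|\,\|\Op_\eps(\sd_2)f\|+O(\eps^2)=o(\eps).
$$
We may also apply~\eqref{eq:key} to $\sd(y,\eta)-\sd(y,\eta_*(y))$. As $|f|=1$, it follows that $\int\sd(y,\eta_*(y))\,dy=0$. However, the $1$-form $\eta_*={\rm Im}\langle dy,y\rangle/\langle y,y\rangle$ vanishes on $V_1$ and $V_2$, so
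$$
\sd(y,\eta_*)=\pm\frac{\zeta_0^2\,d\eta_*(V_1,V_2)}{1+|\eta_*|^2}=\pm\frac{2\,\zeta_0^2}{1+|\eta_*|^2}\,\frac{\langle V_1,V_1\rangle}{\langle y,y\rangle}.
$$
This function has constant sign and is not zero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
We remove from $\M(a)$ the nowhere dense locus of trivial holonomy. The holonomy map is then a submersion~\cite{Vee}. Hence any given non-empty open set contains a surface with holonomy of order exactly $k$, outside the hyperelliptic components, for all large $k$ such that $ka$ is integral. For $g\geq2$ and even $k>3$, the stratum $\M(a,k)$ has exactly one primitive non-hyperelliptic component~\cite[Theorem~1.1]{AA}. This component has a dense leaf by Theorem~\ref{th:main}. Thus any two non-empty open sets are met by a common leaf. The saturation of a non-empty open set is therefore open and dense, and we conclude by Baire's theorem.
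\end{proof}

\section{Fixed part of the Hodge bundle along the leaves}

In this section we prove Proposition~\ref{pr:fixed}. We show that a degenerate surface is a ramified cover of another flat surface, and then we count dimensions.

\subsection{A local symmetry}

Let $Z=t^m$ be the developing map near $x_1$. The surface $T_sX$ is obtained from $X$ by replacing a small disk around $x_1$ with the cyclic cover of degree $m$ of the same $Z$-disk, branched at $Z=s$.

\begin{lemma}\label{lem:symmetry}
If $X$ is degenerate, then there is a holomorphic form $\varphi\notin\CC\omega$, square-integrable and with values in $L$ or $L^{-1}$, such that $\varphi/\omega$ is a function of $Z$ near $x_1$.
\end{lemma}

\begin{proof}
By definition, there are square-integrable holomorphic forms $\varphi_s\notin\CC\omega$ on $T_sX$, with values in $L^{\pm1}$, whose class is constant. Their derivative in $s$ at fixed $Z$ is exact. We write it $dh_s$, where $h_s$ is a holomorphic section of $L^{\pm1}$ outside the marked points, bounded away from $x_1$. If $\sum_jc_j(s)t^j$ is a primitive of $\varphi_s$, with $t^m=Z-s$, then the polar part of $h_s$ at $x_1$ is
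$$
-\sum_{0<j<m}\frac jm\,c_j(s)\,t^{j-m}.
$$
We claim that $\varphi_s$ can be chosen so that $h_s=0$ for all $s$.

The real orders of a non-zero meromorphic section of $L^{\pm1}$ add up to $0$. The orders of $h_s$ at the non-integral points add up to at least $\min(p,q)-g+1$. This proves the claim if $m\leq\min(p,q)-g+1$.

Now let $m=2$. If $\varphi_s$ vanishes at $x_1$ for all $s$, then $h_s$ has no pole. It vanishes by the maximum principle, as $L$ is not trivial. Otherwise, let $\theta$ be a square-integrable holomorphic form with values in $L^{\mp1}$. The residue theorem for $h_s\theta$ shows that $\theta(x_1)=0$ for generic $s$, hence for all $s$. By the computation above, the derivative of any holomorphic family of such forms $\theta$ has no pole. So their classes form a constant subspace. As $p\geq2$ and $q\geq1$, we may replace $\varphi_s$ with one of them, which vanishes at $x_1$. The claim follows.

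Thus $c_j(s)=0$ for $0<j<m$, and $F=\varphi_s/\omega$ does not depend on $s$ on an annulus around $x_1$. It extends holomorphically to the cover branched at $s$, for every small $s$. Let $F_j$ be a non-invariant component of $F$ for the deck group of the annulus. Then $F_j^m$ extends to a holomorphic function of $Z$ on the disk, which vanishes at every small $s$. Hence $F_j=0$.
\end{proof}

\begin{lemma}\label{lem:cover}
If $X$ is degenerate, then there are a flat surface $C'$ and a locally isometric ramified cover $\pi\colon C\to C'$ that factors through $Z$ near $x_1$.
\end{lemma}

\begin{proof}
The multivalued function $F=\varphi/\omega$ is not constant, because $\varphi\notin\CC\omega$ and $L^2$ is not trivial. So $\alpha=d\log F$ is a non-zero meromorphic form on $C$. Set $h=\omega/\alpha$, and consider the meromorphic function $G=dh/\omega$. If $G=0$, then $h$ is a parallel section of $L$. If $G$ is a non-zero constant, then $\omega$ is exact. Both are impossible, so $G$ is not constant.

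The meromorphic functions on $C$ that are functions of $Z$ near $x_1$ form a field containing $G$ and $\alpha/dG$. It defines a cover $\pi\colon C\to C'$ that factors through $Z$ near $x_1$. Both $G$ and $\alpha$ descend to $C'$, and so does the multivalued form $\omega=\alpha\exp\int G\alpha$. Its multipliers have modulus $1$ on a subgroup of finite index, hence everywhere. So it defines a flat metric on $C'$.
\end{proof}

\subsection{Dimension count}

\begin{proof}[Proof of Proposition~\ref{pr:fixed}]
A point is non-degenerate if and only if the common kernel of the maps $\partial_s^iA$ for $i\geq1$ is a line, and their images span. Hence the degenerate locus is closed and analytic.

In a chart, a cover $\pi$ as in Lemma~\ref{lem:cover} defines a subspace $\pi^*H'\subset H$ containing $y$, where $H'$ is the analogue of $H$ for $C'$. There are countably many such subspaces, as they depend only on topological data. Since $y$ is a submersion, it suffices to show that $\dim H'<\dim H$.

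Suppose that both dimensions are equal to $N=p+q\geq3$. Let $d\geq2$ be the degree of $\pi$ and let $g'$ be the genus of $C'$. Let $S$ be the set of non-integral points of $C'$, so that $N=2g'-2+|S|$. For $z\in S$, let $o_z\in\{2,3,\ldots,\infty\}$ be the order of the local holonomy, and let $i_z\leq\lfloor d/o_z\rfloor$ be the number of preimages with trivial local holonomy. The Riemann--Hurwitz formula gives
$$
N=\dim H=d(2g'-2)+\sum_{z\in S}(d-i_z)+R,
$$
where $R$ is the ramification over $C'\setminus S$. The ramification index of $x_1$ is $me'$ for an integer $e'$, and the angle at $\pi(x_1)$ is $2\pi/e'$. If $e'=1$, then $R\geq1$. Otherwise $z=\pi(x_1)$ has $o_z=e'$ and $i_z\leq\lfloor d/o_z\rfloor-1$. In both cases
$$
N\geq d(2g'-2)+\sum_{z\in S}\left(d-\lfloor d/o_z\rfloor\right)+1.
$$
If $g'\geq1$, then the right-hand side exceeds $2g'-2+|S|=N$. If $g'=0$, then $|S|=N+2$. At least two points of $S$ have $o_z\geq3$, since the holonomy is not contained in $\{\pm1\}$. Hence
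$$
0\geq N(\lceil d/2\rceil-1)+2\lceil2d/3\rceil-2d+1.
$$
The right-hand side equals $1$ if $d=2$, and is at least $5d/6-2>0$ if $d\geq3$. This is a contradiction.
\end{proof}

\section{Growth of integrals along the boundary}

Period charts become small near the boundary of the moduli space. In this section we measure their size and bound the integrals that will appear as error terms in the proof of Proposition~\ref{pr:reg}.

\subsection{Statement of the result of the section}

For $u\in V$, let $|u|_X$ be the infimum of $\|\beta\|_\infty$ over the closed bounded $L$-valued forms $\beta$ representing $u$. Let $\B_X$ be the open unit ball of this norm.

If $\|\beta\|_\infty<1$, then the local primitives of $\omega+\beta$ are the charts of a flat structure with the same angles and holonomy. The identity map between the two structures is bi-Lipschitz with constants $1\pm\|\beta\|_\infty$. Hence the period chart $u\mapsto X+u$ is defined, as an immersion, on all of $\B_X$. For $|u|_X\leq1/2$, lengths of paths and both norms change by a factor $e^{O(|u|_X)}$ between $X$ and $X+u$.

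Let $\Omega^\circ$ be the locus where the area lies in $[1/8,8]$. We consider four functions on $\Omega^\circ$:
\begin{itemize}
\item $\rho=1/|\delta|_X$, so that $T_sX$ is defined for $|s|<\rho$;
\item $r$, the radius of the largest Hodge ball centered at $0$ contained in $\pr(\B_X)$;
\item $\kappa$, the supremum of $\|B\|$ on $X+\frac12\B_X$;
\item $M=\log(C/\lambda_1)$, where $\lambda_1$ is the length of the shortest saddle connection and $C$ is chosen so that $M\geq1$.
\end{itemize}
The functions $\log r$ and $M$ are Lipschitz for $|\cdot|$, and $\kappa\lesssim1/\rho$ by the Schwarz lemma. As harmonic forms minimize the $L^2$-norm, $\pr(\B_X)$ is bounded in the Hodge norm, so $r\lesssim1$.

\begin{proposition}\label{pr:growth}
For $j\in\{1,2\}$, $l\geq1$ and $\sigma>0$, we have
$$
\int_{\Omega^\circ\cap\{l\leq M\leq l+1,\ r\leq\sigma\}}\kappa^j\rho^{j-2}\,d\nu\ \lesssim\ l^{-j}\sigma^{3/2},\qquad\text{and}\qquad\nu(\Omega^\circ\cap\{\rho\leq\sigma\})\lesssim\sigma^2.
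$$
\end{proposition}

\subsection{Delaunay cells}

We first compare $|\cdot|_X$ with the norm of Avila--Gou\"ezel--Yoccoz~\cite{AGY}.

\begin{lemma}\label{lem:norm}
We have $|u|_X\asymp\sup_\gamma|u(\gamma)|/{\rm length}(\gamma)$, where $\gamma$ runs over all saddle connections, or only over the edges of a Delaunay triangulation.
\end{lemma}

\begin{proof}
The first supremum $Q$ is clearly at most $|u|_X$. Consider the metric completion of the universal cover of $C\setminus\{x_1,\ldots,x_n\}$. The class $u$ defines a function $F$ on its cone points, equivariant under a representation into rigid motions. It is $Q$-Lipschitz, because geodesics between cone points are chains of saddle connections. The formula
$$
F(z)=\frac1\pi\int_0^{2\pi}e^{i\theta}\inf_x\left({\rm Re}(e^{-i\theta}F(x))+Q\,\dist(z,x)\right)d\theta,
$$
where $x$ runs over the cone points, is an equivariant $2Q$-Lipschitz extension. Its differential represents $u$, so $|u|_X\leq2Q$.

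Every saddle connection is homotopic to a path of Delaunay edges of at most twice its length. This is Xia's theorem on chains of disks~\cite{Xia}, applied to the circumscribed disks of the unfolded triangles that the saddle connection crosses. So the two suprema are comparable.
\end{proof}

There are finitely many triangulations endowed with a holonomy occurring in $\M$. Thus the Delaunay edges form one of finitely many systems of linear forms on $V$. We go through the edges by increasing length and keep those that are independent of the previous ones. We obtain a basis $b_1,\ldots,b_D$ of $V^*$, with lengths $\lambda_1\leq\ldots\leq\lambda_D$. Each edge is a bounded combination of those $b_i$ that are not longer, so
\begin{equation}\label{eq:box}
|u|_X\asymp\max_i|b_i(u)|/\lambda_i.
\end{equation}
We call $b_i$ {\em long} if $\lambda_i$ exceeds a large constant.

\begin{lemma}\label{lem:long}
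A long edge $b_i$ crosses a flat cylinder of circumference $\ell\lesssim1/\lambda_i$, and its component along the core curve is at most $\ell$. The period $w$ of the core curve lies in a finite set of linear forms and vanishes on $K$. It is a combination of edges $b_j$ with $\lambda_j\lesssim1/\lambda_i$.
\end{lemma}

\begin{proof}
We follow Masur--Smillie~\cite[Section~5]{MS}. The edge is a chord of an immersed disk of radius at least $\lambda_i/2$ without marked points in its interior. The shortest geodesic loop at the center is simple and has bounded length. The holonomy of simple loops takes finitely many values. If it were non-trivial here, then the corresponding rotation would have a fixed point in the disk, where the immersion would not be locally injective.

So the loop is the core of a cylinder of height $\gtrsim\lambda_i$, and $\ell\lesssim1/\lambda_i$. The translates of the endpoints of $b_i$ by the core are not inside the disk, which bounds the component of $b_i$ along the core. This description applies to every Delaunay edge that meets the central curve of the cylinder. So this curve crosses each edge at most once, which leaves finitely many possibilities for $w$.

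The form $w$ vanishes on $K$ because the core is closed with trivial holonomy. Finally $|w(u)|\leq\ell\,|u|_X$, so by~\eqref{eq:box} the coefficient of $b_j$ in $w$ is $O(\ell/\lambda_j)$. It takes finitely many values, so it vanishes unless $\lambda_j\lesssim\ell$.
\end{proof}

A {\em cell} is the subset of $\Omega^\circ$ obtained by fixing the Delaunay triangulation with its holonomy, the basis, the forms $w$, and the integer parts of the $\log\lambda_i$. By~\eqref{eq:box}, $\rho$ is constant on a cell up to a bounded factor.

\begin{lemma}\label{lem:cell}
If $X$ belongs to a cell $U$, then $\nu(U)\lesssim\lambda_1^2\lambda_2^2$ and $\nu(U)\lesssim\rho^2\,r(X)^2$.
\end{lemma}

\begin{proof}
Once the value of $w$ is given, a long edge is confined to a planar region of bounded area. As $w$ involves no long edge, Fubini's theorem gives $\nu(U)\lesssim\prod_i\min(\lambda_i,1)^2$.

For the second bound, the image of $U$ in $H$ lies in a translate of a bounded multiple of $\pr(\B_X)$. This set is convex, bounded, invariant under the unit circle, and has inradius $r(X)$. So a complex linear form of Hodge norm $1$ is at most $r(X)$ on it, and its volume is $O(r(X)^2)$.

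Let $b_i$ be the first basis element that does not vanish on $K$. We have $\lambda_i\lesssim\rho$ by~\eqref{eq:box}. We complete $b_i$ to coordinates on $K$ using other basis elements. The forms $w$ are constant on the fibers of $\pr$, so these fibers meet $U$ in sets of volume $O(\lambda_i^2)=O(\rho^2)$.
\end{proof}

We say that a cell is {\em cuspidal} if $b_1(\delta)\neq0$. These cells correspond to cusps of the $T$-orbits, and $\rho\asymp\lambda_1$ on them.

\begin{lemma}\label{lem:cusp}
On a cuspidal cell, we have $\kappa\rho\lesssim1/(1+\log(\lambda_2/\lambda_1))$.
\end{lemma}

\begin{proof}
We may assume that $\lambda_2/\lambda_1$ is large. We transport $b=b_1$ by the flat connection. Let $\Lambda$ be the length of the shortest saddle connection whose linear form is not proportional to $b$. The function $\log\Lambda$ is Lipschitz for $|\cdot|$. By the comparison with Delaunay paths, $\Lambda\gtrsim\lambda_2$ on $X+\frac12\B_X$, where also $|b|\asymp\lambda_1$.

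As $|\delta(\gamma)|\leq2$ for every saddle connection, Lemma~\ref{lem:norm} gives $|\delta|\lesssim1/\min(|b|,\Lambda)$. We parametrize the $T$-orbit of a point of $X+\frac12\B_X$ by $\log b$. This parametrization has bounded speed for $|\cdot|$ as long as $|b|\leq\Lambda$. Hence it extends to a disk of radius $\gtrsim\log(\lambda_2/\lambda_1)$, and we apply the Schwarz lemma to $A$ on this disk.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:growth}]
We consider the cells $U$ that meet the domain of integration, so that $\lambda_1\asymp e^{-l}$.

If $U$ is not cuspidal, then $\rho\gtrsim\lambda_2$. Lemma~\ref{lem:cell} gives
$$
\nu(U)/\rho^2\lesssim\min(\sigma^2,e^{-2l})\leq\sigma^{3/2}e^{-l/2}.
$$
We have $\lambda_D\lesssim1/\lambda_1$ by Lemma~\ref{lem:long}, so there are $O(l^D)$ such cells. As $\kappa\rho\lesssim1$, their contribution is $O(l^{-2}\sigma^{3/2})$.

If $U$ is cuspidal, then no form $w$ is proportional to $b_1$. So Lemma~\ref{lem:long} gives $\lambda_2\lesssim1$ and $\lambda_D\lesssim1/\lambda_2$. We write $\lambda_2\asymp e^{-l'}$ with $1\leq l'\leq l$. There are $O(l'^D)$ cells for given $(l,l')$, and each satisfies $\nu(U)/\rho^2\lesssim\min(\sigma^2,e^{-2l'})$. By Lemma~\ref{lem:cusp}, their contribution is at most a constant times
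$$
\sigma^{3/2}\sum_{1\leq l'\leq l}\frac{l'^De^{-l'/2}}{(1+l-l')^j}\ \lesssim\ l^{-j}\sigma^{3/2}.
$$

The same bounds show that the sum of $\nu(U)/\rho^2$ over all non-cuspidal cells is finite. They also show that the cuspidal cells with $\rho\asymp e^{-l}$ have total measure $O(e^{-2l})$. This proves the second inequality.
\end{proof}

\section{Integration by parts along the leaves}

In this section we prove Proposition~\ref{pr:reg}. We measure the oscillation of an invariant function with a kernel adapted to the Hodge norm. The leafwise Laplacian of this oscillation has a small integral, and it is almost non-negative after summing over scales.

\subsection{A convolution kernel}

We fix a smooth radial function $\psi(\|v\|)$ on $\CC^{p+q}$, supported in a small ball, whose Fourier transform $\Psi(\|\eta\|)$ is decreasing with $\Psi(0)=1$ and $\Psi''(0)<0$. To construct it, let $\Phi$ be the Fourier transform of a radial bump function, and take $\Psi(t)$ proportional to $\int_t^\infty\tau\Phi(\tau)^2d\tau$. This is an even entire function of exponential type that decreases rapidly on $\RR$, so the Paley--Wiener theorem applies.

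We set $G(t)=\int_0^t(1-\Psi(\tau))\,d\tau/\tau$. For a flat section $\eta$, Lemma~\ref{lem:hodge} gives
\begin{equation}\label{eq:positive}
\Delta G(\|\eta\|)=(1-\Psi(\|\eta\|))\,\Delta\log\|\eta\|-\|\eta\|\Psi'(\|\eta\|)\,\big|\partial_s\log\|\eta\|\big|^2\ \gtrsim\ \frac{E(\eta)}{1+\|\eta\|^2}.
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $J(y,v)$ be a real smooth function on $\RR^d\times\RR^d$, bounded with all its derivatives. Assume that it is even in $v$, supported in $|v|\leq1$, and that $\int J\,dv=0$. Then
$$
\sa_J(y,\eta)=\int_0^1\!\int J(y,v)\,|e^{i\tau\eta\cdot v}-1|^2\,dv\,\frac{d\tau}\tau
$$
is a symbol. For $f\in L^2$ and $0<h'<h\leq1$, we have
$$
\int_{h'}^h\!\iint J(y,v)\,|f(y+\tau v)-f(y)|^2\,dv\,dy\,\frac{d\tau}\tau=(\Op_h(\sa_J)f,f)-(\Op_{h'}(\sa_J)f,f)+O(h^2\|f\|^2).
$$
The second term tends to $0$ with $h'$.
\end{lemma}

\begin{proof}
The function $\sfc(y,\eta)=-2\int Je^{i\eta\cdot v}dv$ is Schwartz in $\eta$ and vanishes at $\eta=0$. So $\sa_J=\int_0^1\sfc(y,\tau\eta)\,d\tau/\tau$ is a symbol. It vanishes at $\eta=0$, which gives the last statement.

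For fixed $\tau$, we replace $y$ by $y-\tau v/2$ and expand $J(y-\tau v/2,v)$. The linear term is odd in $v$, so it does not contribute. Up to $O(\tau^2\|f\|^2)$, the double integral is therefore
$$
\iint J(y,v)\,|f(y+\tau v/2)-f(y-\tau v/2)|^2\,dv\,dy.
$$
The two squares contribute $O(\tau^2\|f\|^2)$, because $\int J\,dv$ and $\int vJ\,dv$ vanish. The cross terms give exactly $(\Op_\tau(\sfc)f,f)$. It remains to integrate in $\tau$.
\end{proof}

The volume form of the Hodge norm is flat, so $\int\Delta\psi(\|v\|)\,dv=0$. Thus the lemma applies to $J=W\Delta\psi(\|v\|)$, where $W\geq0$ is a bump function on a transversal to the leaves. In this case $\sa_J=2W\Delta G(\|\eta\|)$, which is non-negative by~\eqref{eq:positive}.

\subsection{The global identity}

Let $f$ be an invariant function with $|f|\leq1$. If $v\in H$ and $\|v\|_X<r(X)$, then we set $f(X+v)=f(X+u)$ for a lift $u\in\B_X$. This does not depend on the lift, because $\B_X$ is convex. On $\{r\geq\sigma\}$ we define
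$$
U_\sigma(X)=\int_H|f(X+\sigma v)-f(X)|^2\,\psi(\|v\|_X)\,dv.
$$
The first factor of the integrand is locally constant along $T$-orbits, so $\nabla$ and $\Delta$ act only on $\psi$. In particular $|\nabla U_\sigma|\lesssim\|B\|$ and $|\Delta U_\sigma|\lesssim\|B\|^2$.

Let $\varpi\geq0$ be a smooth function of the area, supported in $[1/2,2]$ and equal to $1$ near $1$. We set $R=\min(r,M^{-1/2})$ and $\chi_\sigma=\chi(R/\sigma)$, where $\chi$ is a smooth cut-off equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The function $\varpi\chi_\sigma$ is Lipschitz with compact support.

Where $\nabla\chi_\sigma\neq0$ there are two cases. Either $r\leq2\sigma$, $M\leq\sigma^{-2}$ and $|\nabla\chi_\sigma|\lesssim1/\rho$, or $M\asymp\sigma^{-2}$ and $|\nabla\chi_\sigma|\lesssim\sigma^2/\rho$. The measure $\varpi\nu$ is $T$-invariant, so we may integrate by parts. For small $\sigma$, Proposition~\ref{pr:growth} with $j=1$ gives
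$$
\left|\int\chi_\sigma\,\Delta U_\sigma\,\varpi\,d\nu\right|\lesssim\int_{\Omega^\circ}\kappa\,|\nabla\chi_\sigma|\,d\nu\lesssim\sigma^{3/2}|\log\sigma|.
$$
For a function $F$ on $\Omega$ and $0<\eps'<\eps$, we set
$$
I(F)=\int_{\eps'}^\eps\int F\,\chi_\sigma\,\Delta U_\sigma\,\varpi\,d\nu\,\frac{d\sigma}\sigma.
$$
We have just proved that
\begin{equation}\label{eq:total}
I(1)=O(\eps^{5/4}).
\end{equation}
Besides, Proposition~\ref{pr:growth} with $j=2$ gives $\int_{\Omega^\circ\cap\{R\leq\sigma\}}\kappa^2d\nu\lesssim\sigma^{3/2}$. Hence
\begin{equation}\label{eq:tail}
\int_{\Omega^\circ}\kappa^2\,d\nu<\infty,\qquad\text{and}\qquad\int_{\Omega^\circ}\kappa^2\min(1,\eps^2/R^2)\,d\nu\lesssim\eps^{3/2}.
\end{equation}

\subsection{Localization}

Let $0\leq\theta\leq1$ be a smooth function on $\Omega$, supported in a small neighborhood of $X_0$ and positive at $X_0$.

\begin{lemma}\label{lem:lower}
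We have $\liminf_{\eps'\to0}I(1-\theta)\geq-O(\eps^{3/2})$.
\end{lemma}

\begin{proof}
We first construct a continuous partition of unity. For $Y\in\Omega$, we rescale a fixed bump function by the John ellipsoid of $\B_Y$. This gives a function $\theta_Y\geq0$ on $V$, of integral $1$ and supported in $\frac1{100}\B_Y$. Consider $S(X)=\int\theta_Y(X-Y)\,d\nu(Y)$, computed in the chart at $X$. As the norms $|\cdot|$ at nearby points are comparable, $S\asymp1$ and all the derivatives of $S$ are bounded for $|\cdot|$. We set
$$
W_Y(u)=\theta_Y(u)\cdot\big((1-\theta)\varpi/S\big)(Y+u).
$$
This function vanishes unless $Y\in\Omega^\circ$, and its derivatives are $O(1/\vol(\B_Y))$ for $|\cdot|_Y$. By Fubini's theorem, $I(1-\theta)=\int I_Y\,d\nu(Y)$, where
$$
I_Y=\int_{\eps'}^\eps\int_VW_Y(u)\,(\chi_\sigma\Delta U_\sigma)(Y+u)\,du\,\frac{d\sigma}\sigma.
$$

We fix $Y$, and evaluate $r$, $R$ and $\kappa$ at $Y$. There is a small constant $c$ such that, on the support of $W_Y$, we have $\chi_\sigma=1$ for $\sigma\leq cR$ and $\chi_\sigma=0$ for $\sigma\geq R/c$. So the range $\sigma\geq cR$ contributes $O(\kappa^2)$ to $I_Y$, and it is empty unless $\eps\geq cR$.

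For the remaining range, we choose a linear section $\iota\colon H\to V$ with $|\iota v|_Y\lesssim\|v\|_Y/r$, by lifting an orthonormal basis. We slice $V$ by the spaces $u_0+\iota H$ for $u_0\in K$, parametrized by $z\mapsto u_0+r\,\iota z$. On each slice we have the integral of Lemma~\ref{lem:kernel}, with
$$
J=W_Y\,\Delta\psi(\|v\|),\qquad\tau=\sigma/r,\qquad h=\min(\eps,cR)/r,
$$
and with $f$ replaced by $0$ outside $\frac12\B_Y$.

The function $\Delta\psi(\|v\|)$ is a hermitian form in $\partial_sA$ whose coefficients are smooth functions of $(A,v)$. The maps $A$ and $\partial_sA$ are holomorphic on $\B_Y$. On $\frac12\B_Y$ they are bounded by $1/2$ and $O(\kappa)$ respectively. By the Cauchy estimates, all the derivatives of $J$ in $(z,v)$ are $O(\kappa^2/\vol(\B_Y))$.

As $\sa_J\geq0$, we may apply Lemma~\ref{lem:kernel} and~\eqref{eq:FP} on each slice, and then integrate over $u_0$. Altogether we obtain
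$$
|I_Y|\lesssim\kappa^2,\qquad\text{and}\qquad\liminf_{\eps'\to0}I_Y\geq-O\big(\kappa^2\min(1,\eps^2/R^2)\big).
$$
We conclude by Fatou's lemma and~\eqref{eq:tail}.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{pr:reg}]
We may assume that $\eps$ is small, so that $\varpi\chi_\sigma=1$ on the support of $\theta$. Integrating over the fiber of $\pr$ above $y$, we set
$$
\sa(y,\eta)=2\int_{\pr^{-1}(y)}\theta\,\Delta G(\|\eta\|),\qquad \overline E_y(\eta)=\int_{\pr^{-1}(y)}\theta\,E(\eta).
$$
Lemma~\ref{lem:kernel} shows that $I(\theta)=(\Op_\eps(\sa)f,f)+O(\eps^2)+o(1)$ as $\eps'\to0$. We also have $I(\theta)=I(1)-I(1-\theta)$. So~\eqref{eq:total} and Lemma~\ref{lem:lower} give $(\Op_\eps(\sa)f,f)\lesssim\eps^{5/4}$, with a constant independent of $f$.

By~\eqref{eq:positive}, we have $\sa\gtrsim\overline E_y(\eta)/(1+|\eta|^2)$. The non-negative hermitian form $\overline E_y$ vanishes on $\CC y$, because $y$ stays in $H^{1,0}$ along the leaves. For $y=y_0$ its kernel is exactly $\CC y_0$, by Lemma~\ref{lem:hodge} and the non-degeneracy of $X_0$. By continuity, $\overline E_y(\eta)\gtrsim\dist(\eta,\CC y)^2$ for $y$ near $y_0$.
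\end{proof}

\section{Weak mixing of the Rel flow}

It remains to pass from the foliation to the flow. The circle action rotates the direction in which $x_1$ moves, and this symmetry is enough.

\begin{lemma}\label{lem:flow}
Let $\mathcal Z$ be an orbifold with a finite smooth measure $\mu$. Assume that $\mu$ is preserved by a local action $T$ of $\CC$ and by an action of the circle that conjugates $T_s$ to $T_{e^{i\theta}s}$. Assume also that $T_sz$ is defined for $|s|<\rho(z)$, where $\mu(\rho\leq\sigma)\lesssim\sigma^2$. Then the flow $(T_s)_{s\in\RR}$ is complete almost everywhere, and every bounded function invariant under this flow is invariant under $T$.
\end{lemma}

\begin{proof}
Let $D_1$ and $D_2$ be the generators of the real and imaginary directions, and let $D_\pm=D_1\pm iD_2$.

\smallskip\noindent{\em An energy inequality.} Let $u$ be a function such that $u$, $D_1u$ and $D_2u$ are in $L^2$. We assume that the orbit map is defined on a disk of fixed radius at every point of its support. Let $u_j$ be its Fourier components for the circle action. Mollifying along the orbits and integrating by parts, we get $\|D_+u_j\|=\|D_-u_j\|$. We call this number $d_j$; it tends to $0$ as $|j|\to\infty$.

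The operators $D_\pm$ shift the index by one in opposite directions. So $2(D_1u)_j$ and $2i(D_2u)_j$ are the sum and the difference of two vectors of norms $d_{j-1}$ and $d_{j+1}$. Hence $|d_{j+1}^2-d_{j-1}^2|\leq4\|(D_1u)_j\|\,\|(D_2u)_j\|$. Summing over $j$, we obtain
\begin{equation}\label{eq:energy}
\sup_jd_j^2\leq4\,\|D_1u\|\,\|D_2u\|.
\end{equation}

\smallskip\noindent{\em Thin rectangles.} For $t\geq1$, set $|s|_t=\max(|{\rm Re}\,s|/t,\,t\,|{\rm Im}\,s|)$. Let $\rho_t(z)$ be the largest $\sigma\leq1$ such that the orbit map of $z$ extends to $\{|s|_t<\sigma\}$. This function is $1$-Lipschitz along the orbits for $|\cdot|_t$. The rectangle is covered by a chain of $O(t^2)$ disks of radius $2\sigma/t$ centered on the real axis. As $T$ preserves $\mu$, we have $\mu(\rho_t<\sigma)\lesssim\sigma^2$, uniformly in $t$. Taking $\sigma=t^{-1/2}$ shows that the flow is complete almost everywhere.

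\smallskip\noindent{\em Approximation.} Let $f$ be bounded with $D_1f=0$, and fix a small $\alpha>0$. Let $\chi$ be equal to $0$ for $\rho_t\leq\alpha^2$, to $1$ for $\rho_t\geq\alpha$, and affine in $\log\rho_t$ in between. The bound on $\mu(\rho_t<\sigma)$ gives
$$
t^2\|D_1\chi\|^2+t^{-2}\|D_2\chi\|^2\lesssim1/|\log\alpha|.
$$
Let $f_t$ be the mollification of $f$ in the imaginary direction at scale $\alpha^2/(2t)$. On $\{\rho_t\geq\alpha^2\}$ it is well defined and $D_1f_t=0$. By continuity of translations in $L^2$, the norms of $f_t-f$ and of $t^{-1}D_2f_t$ on this set tend to $0$ as $t\to\infty$.

So for large $t$, the function $u=\chi f_t$ satisfies $\|u-f\|\lesssim\alpha$ and $\|D_1u\|\,\|D_2u\|\lesssim1/|\log\alpha|$. We let $\alpha$ go to $0$ in~\eqref{eq:energy}. This shows that $D_+$ and $D_-$ annihilate every Fourier component of $f$, as a distribution. Hence $D_2f=0$.
\end{proof}

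\begin{proof}[End of the proof of Theorem~\ref{th:flow}]
By Proposition~\ref{pr:growth}, the lemma applies to $\Omega_1$, and to $\Omega_1\times\Omega_1$ with the diagonal actions. If $x_1$ is the only integral point, then the $T$-orbits are the isomonodromic leaves. So the flow is ergodic by the first part of the theorem.

Let $f$ be an eigenfunction of the flow, with $|f|=1$ and $D_1f=i\lambda_1f$. The function $f\otimes\bar f$ is invariant under the diagonal flow. By the lemma, $D_2f\otimes\bar f+f\otimes D_2\bar f=0$, so $D_2f=i\lambda_2f$ for some real number $\lambda_2$. The rotations of $f$ are then eigenfunctions of the flow with eigenvalues $\lambda_1\cos\theta+\lambda_2\sin\theta$. As the flow has countably many eigenvalues, we have $\lambda_1=\lambda_2=0$, and $f$ is constant.
\end{proof}

\end{document}
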